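\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theom}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\ov}{\overline}
\newcommand{\N}{\mathbb N}
\newcommand{\Egrp}{\mathsf E_{\mathrm{grp}}}
\newcommand{\ES}{\mathsf E_{S_\infty}}
\newcommand{\Einf}{\mathsf E_\infty}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[The complexity of isomorphism of Polish groups]{The complexity of isomorphism for locally compact, Roelcke precompact and oligomorphic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

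\begin{abstract}
We determine the exact Borel complexity of topological isomorphism in three classes of Polish groups. It is that of graph isomorphism for locally compact groups, of the complete orbit equivalence relation for Roelcke precompact groups, and of the universal countable Borel equivalence relation for oligomorphic groups. The first two results give the optimal form of a theorem of C. Rosendal and J. Zielinski. The third answers a question of A. S. Kechris, A. Nies and K. Tent and shows that bi-interpretability of $\omega$-categorical structures is not smooth.
\end{abstract}

\maketitle

\section{Introduction}
Our subject is the difficulty of classifying Polish groups up to topological isomorphism. In \cite{RZ}, C. Rosendal and J. Zielinski showed that locally compact and Roelcke precompact Polish groups can be recovered from canonical compactifications. They deduced that, in either class, isomorphism is Borel reducible to the complete orbit equivalence relation $\Egrp$. For the non-Archimedean members of these classes they lowered the bound to $\ES$, that is, to isomorphism of countable graphs. The latter bound was found independently by A. S. Kechris, A. Nies and K. Tent \cite{KNT}, who also proved that it is attained. Some restriction on the groups is necessary, since isomorphism is complete analytic for Polish groups \cite{FLR} and even for procountable groups \cite{DDSWY}.

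Without the non-Archimedean hypothesis, this places both problems somewhere between $\ES$ and $\Egrp$. We show that they lie at opposite ends of this interval. For locally compact groups, the upper bound of \cite{RZ} can be lowered all the way.

\begin{theom}[See Theorem \ref{lc}]
Topological isomorphism of locally compact Polish groups is Borel bireducible with $\ES$. In particular, these groups are classifiable by countable structures.
\end{theom}

Such a group need not have any proper open subgroup, so the countable structures of \cite{KNT,RZ} are not available. We use instead a canonical locally compact space of length functions on the group. This leads to metric structures of the kind classified by M. Malicki \cite{Malicki}.

For Roelcke precompact groups, on the other hand, the bound of \cite{RZ} is sharp.

\begin{theom}[See Theorem \ref{rpc}]
Topological isomorphism of Roelcke precompact Polish groups is Borel bireducible with $\Egrp$. This remains true for topologically simple Roelcke precompact groups.
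\end{theom}

The groups used here are the automorphism groups of generic Lipschitz maps onto a metric space $X$. Such maps were constructed by M. Doucha \cite{Doucha}, and our main task is to recover $X$ from the topological group alone. As a by-product, every Polish group is the outer automorphism group of a Roelcke precompact group.

The same idea has a discrete counterpart, which applies to oligomorphic groups. Their isomorphism relation was bounded by $\ES$ in \cite{KNT,RZ} and then, by A. Nies, P. Schlicht and K. Tent \cite{NST}, by the universal countable Borel equivalence relation $\Einf$. Both \cite{KNT} and \cite{NST} ask whether there is any lower bound beyond equality of real numbers. Smoothness is known for several subclasses, such as the groups without algebraicity \cite{NP}; see also \cite{FP}.

\begin{theom}[See Theorem \ref{olig}]
Topological isomorphism of oligomorphic groups is Borel bireducible with $\Einf$.
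\end{theom}

In model theoretical terms, this reads as follows.

\begin{theom}[See Theorem \ref{biint}]
Bi-interpretability of countable $\omega$-categorical structures is Borel bireducible with $\Einf$, and hence is not smooth.
\end{theom}

Sections \ref{sec:lc}, \ref{sec:rpc} and \ref{sec:olig} rely only on Section \ref{sec:prelim} and may be read in any order.

\section{Preliminaries}\label{sec:prelim}

\subsection{Borel reducibility}
We write $\mathsf E\leqslant_B\mathsf F$ for Borel reducibility and refer to \cite{Gao} for background. The relations $\Einf$, $\ES$ and $\Egrp$ are complete for, respectively, countable Borel equivalence relations, orbit equivalence relations of $S_\infty$, and orbit equivalence relations of Polish groups. They form a strictly increasing chain, and $\Einf$ is not smooth. A relation is \emph{classifiable by countable structures} if it reduces to isomorphism of countable structures in a countable language, or equivalently to $\ES$.

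We shall use two known realisations of these degrees. Homeomorphism of non-empty compact subsets of the Hilbert cube $\mathcal Q$ is bireducible with $\Egrp$ \cite{Zielinski}. Isomorphism of connected locally finite graphs with vertex set $\N$ is bireducible with $\Einf$ (\cite{JKL}, see also \cite[Chapter 13]{Gao}).

\subsection{Spaces of groups}
Following \cite{RZ}, we fix a universal Polish group $\mathbb G$ with a compatible left-invariant metric $d_{\mathbb G}$, and regard Polish groups as closed subgroups of $\mathbb G$, with the Effros Borel structure. The sets $\mathbf{LCG}$ and $\mathbf{RPC}$ of locally compact and of Roelcke precompact subgroups are Borel. Here $G$ is \emph{Roelcke precompact} if for each identity neighbourhood $V$ there is a finite set $F$ with $G=VFV$. We also fix Borel maps $s_n$ such that $(s_n(G))_n$ is a dense sequence in $G$. Every Polish group embeds as a closed subgroup of $\mathbb G$, so for lower bounds it is enough to produce closed subgroups of any one Polish group.

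A closed subgroup of $S_\infty$ is \emph{oligomorphic} if it has finitely many orbits on $\N^n$ for every $n$. These groups form a Borel set $\mathbf{OLG}$ of closed subsets of $S_\infty$.

\subsection{Length functions and stabilisers}
A \emph{length function} on a group $G$ is a map $\ell\colon G\to[0,\infty)$ with $\ell(1)=0$, $\ell(g\inv)=\ell(g)$ and $\ell(gh)\leqslant\ell(g)+\ell(h)$. If $G$ acts on a set, $G_F$ denotes the pointwise stabiliser of a subset $F$, and $G_a=G_{\{a\}}$. Isometry groups carry the topology of pointwise convergence, and $\|\cdot\|$ is the supremum norm. For subsets $F,F'$ of a metric space, $d(F,F')$ is the infimum of the distances between their points.

\section{Locally compact groups}\label{sec:lc}

\begin{thm}\label{lc}
Topological isomorphism on $\mathbf{LCG}$ is Borel bireducible with $\ES$.
\end{thm}

Discrete groups already give the lower bound \cite[Section 4]{KNT}, so only the upper bound is at issue.

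A locally compact group $L$ is \emph{almost connected} if its quotient by the identity component is compact. Open subgroups of such a group have finite index and are again almost connected. We use two classical facts \cite{MZ,Tao}. By van Dantzig's theorem, each compact subgroup of a locally compact group lies in an almost connected open subgroup. By the Gleason--Yamabe theorem, each identity neighbourhood of an almost connected group $L$ contains a compact normal subgroup $N$ such that $L/N$ is a Lie group with finitely many components.

\subsection{Piecewise proper structures}
Fix a countable relational language. A \emph{piecewise proper structure} is a non-empty separable metric space $X$, with distances in $[0,\infty]$, whose closed balls of finite radius are compact, together with predicates $P\colon X^k\to[0,1]$ that are $1$-Lipschitz in each variable. Isomorphisms are surjective isometries preserving the predicates. The classes of the relation $d(x,y)<\infty$ are called \emph{blocks}. A structure is coded by the values of the metric and the predicates on a dense sequence, and the codes form a standard Borel space.

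\begin{prop}\label{pp}
Isomorphism of piecewise proper structures is classifiable by countable structures.
\end{prop}

This is a special case of Malicki's theorem on locally compact metric structures \cite{Malicki}. We include a direct proof, which starts with an inverse limit argument.

\begin{lem}\label{ML}
Let $L_1\leftarrow L_2\leftarrow\cdots$ be continuous homomorphisms of almost connected locally compact groups. Suppose that $L_n$ acts simply transitively on a non-empty set $T_n$ and that $T_1\leftarrow T_2\leftarrow\cdots$ are equivariant maps. Then $\varprojlim T_n\neq\emptyset$.
\end{lem}

\begin{proof}
Choose compact normal subgroups $N_n$ so that $L'_n=L_n/N_n$ is a Lie group and $N_{n+1}$ is mapped into $N_n$. The last condition holds for all sufficiently small $N_{n+1}$, because $L_n'$ has no small subgroups. Then $L_n'$ acts simply transitively on the set $T_n'$ of $N_n$-orbits in $T_n$.

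Fix $n$. The images of the Lie algebras of the $L'_m$, $m\geqslant n$, in that of $L_n'$ decrease, so are eventually constant. Hence so are the images of the identity components. As each $L_m'$ has finitely many components, the images of the groups $L'_m$ in $L_n'$ are eventually constant too. The image of $T'_m$ in $T'_n$ is an orbit of the image of $L_m'$, and is therefore also eventually constant.

These eventual images form an inverse system with surjective maps. So there are $N_n$-orbits $O_n\subseteq T_n$ with $O_{n+1}$ mapped into $O_n$. With the topology transferred from $N_n$, each $O_n$ is compact and the maps are continuous, whence $\varprojlim O_n\neq\emptyset$.
\end{proof}

Let $X$ be piecewise proper and give $X^n$ the maximum metric. For $a\in X^n$, let $A(a)$ be the union of the blocks containing a coordinate of $a$. Let $\at(a)$ be the family of all numbers $e^{-d(a_i,a_j)}$ and $P(a_{i_1},\dots,a_{i_k})$, a point of a compact metrisable cube $S_n$. Set
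$$
\tau(a)=\Big(\ov{\{\at(a,y)\mid y\in A(a)^m\}}\Big)_{m\geqslant0}\ \in\ Z_n:=\prod_mK(S_{n+m}),
$$
where $K(\cdot)$ is the hyperspace of compact sets. The next lemma is a version of M. Gromov's argument for compact metric spaces; compare \cite{RZ}.

\begin{lem}\label{types}
The map $\tau\colon X^n\to Z_n$ is continuous. For $n$-tuples $a,b$, possibly from different structures, $\tau(a)=\tau(b)$ if and only if some isomorphism $A(a)\to A(b)$ sends $a$ to $b$.
\end{lem}

\begin{proof}
Continuity holds because $A(a)$ is locally constant and each coordinate of $\at(a,y)$ is Lipschitz in $a$, uniformly in $y$. Isomorphisms clearly preserve $\tau$.

Suppose $\tau(a)=\tau(b)$ and let $(y_j)$ be dense in $A(a)$. Choose $z^m\in A(b)^m$ so that $\at(b,z^m)$ and $\at(a,y_1,\dots,y_m)$ differ by less than $1/m$ in the coordinates given by the metric and the first $m$ predicates. For fixed $j$, the points $z_j^m$ eventually stay within bounded distance of some $b_i$. Passing to a subsequence, we may assume that $z^m_j\to z_j$ for every $j$. Then $a\mapsto b$, $y_j\mapsto z_j$ extends to an embedding $\varphi\colon A(a)\to A(b)$. Symmetrically, there is an embedding $\psi\colon A(b)\to A(a)$ with $\psi(b)=a$. Now $\varphi\psi$ maps each compact ball around each $b_i$ isometrically into itself, hence onto itself. So $\varphi$ is surjective.
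\end{proof}

Let $H(a)$ be the group of automorphisms of $A(a)$ that preserve each block. By the Arzel\`a--Ascoli theorem, the sets $\{h\in H(a)\mid d(ha,a)\leqslant R\}$, $R<\infty$, are compact. In particular, $H(a)$ is locally compact.

Fix countable bases for the spaces $Z_n$. Given a basic open $U\subseteq Z_n$ and a rational $\epsilon>0$, a \emph{$(U,\epsilon)$-piece} is a class of the equivalence relation on $\tau\inv(U)$ generated by the pairs at distance $<\epsilon$. A piece is open, is relatively closed in $\tau\inv(U)$, and lies in a single product of blocks. An isomorphism $\varphi\colon A(a)\to A(b)$ with $\varphi(a)=b$ carries the $(U,\epsilon)$-piece of $a$ onto that of $b$. Thus, if $a\in C$, the setwise stabiliser of $C$ in $H(a)$ is the open subgroup $\{h\mid ha\in C\}$.

Call a piece $C$ \emph{tame} if it has a bounded subset $C_0$ with $\tau(C_0)$ dense in $\tau(C)$. In that case $\ov{C_0}$ is compact, so $\ov{\tau(C)}=\tau(\ov{C_0})$. Since $\ov C\cap\tau\inv(U)=C$, we get
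\begin{equation}\label{tame}
\tau(C)=U\cap\ov{\tau(C)}.
\end{equation}

\begin{lem}\label{pieces}
Let $a\in X^n$, let $O\leqslant H(a)$ be an open subgroup containing the stabiliser of $a$, and let $\delta>0$. Then $a$ lies in a tame piece $C\subseteq O\cdot B(a,\delta)$ whose setwise stabiliser in $H(a)$ is almost connected.
\end{lem}

\begin{proof}
By van Dantzig's theorem, we may shrink $O$ so that it is almost connected. By compactness, there is a rational $0<\epsilon\leqslant\delta$ such that $d(ha,a)<3\epsilon$ implies $h\in O$. The set
$$
S=\{y\in X^n\mid d(y,a)\leqslant2\epsilon\ \&\ d(y,H(a)a)\geqslant\epsilon\}
$$
is compact, and $\tau(a)\notin\tau(S)$ by Lemma \ref{types}. Pick a basic $U\ni\tau(a)$ disjoint from $\tau(S)$, and let $C$ be the $(U,\epsilon)$-piece of $a$.

Suppose that $y\in oB(a,\epsilon)$ with $o\in O$, and that $y'\in\tau\inv(U)$ satisfies $d(y,y')<\epsilon$. Then $o\inv y'$ is within $2\epsilon$ of $a$ and is not in $S$, so $d(o\inv y',ha)<\epsilon$ for some $h\in H(a)$. As $d(ha,a)<3\epsilon$, we have $h\in O$ and $y'\in O\cdot B(a,\epsilon)$. By induction along chains, $C\subseteq O\cdot B(a,\epsilon)$.

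Let $L$ be the setwise stabiliser of $C$. If $h\in L$, then $d(ha,oa)<\epsilon$ for some $o\in O$, so $h\in O$. Thus $L$ is an open subgroup of $O$. It is therefore almost connected, and $O=LF$ for a finite set $F$. The set $C_0=C\cap F\cdot B(a,\epsilon)$ is bounded and $C=LC_0$, so $\tau(C)=\tau(C_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pp}]
Let $\mathfrak A(X)$ be the countable structure whose elements are the tame pieces, each labelled by its data $(n,U,\epsilon)$. It has the following relations:
\begin{enumerate}
\item for each label, the set of pieces with that label;
\item for each basic open $U'$, the set of pieces $C$ with $\tau(C)\cap U'\neq\emptyset$;
\item for all $i,j$, the relation ``the $i$th coordinates of $C$ and the $j$th coordinates of $C'$ lie in the same block'';
\item the relation $\pr(C)\subseteq\ov{C'}$, where $\pr$ deletes the last coordinate.
\end{enumerate}

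The structure $\mathfrak A(X)$ can be computed in a Borel way from a code with dense sequence $D$. Indeed, $\tau$ can be computed on $D^n$, and $D^n$ is dense in every piece. Two points of $D^n\cap\tau\inv(U)$ lie in the same piece exactly when an $\epsilon$-chain in $D^n\cap\tau\inv(U)$ joins them. So pieces may be named by tuples from $D$, and tameness and (1)--(4) are expressed by quantifying over such tuples.

Isomorphic $X$ and $X'$ give isomorphic countable structures. Conversely, let $\sigma\colon\mathfrak A(X)\to\mathfrak A(X')$ be an isomorphism. Every block contains a tame piece. So, by (3), there is a bijection $B\mapsto B'$ between the blocks of $X$ and of $X'$ such that $C\subseteq B_1\times\dots\times B_n$ implies $\sigma C\subseteq B_1'\times\dots\times B_n'$.

Take a sequence $a_1,a_2,\dots$ meeting every block of $X$. Put $a^n=(a_1,\dots,a_n)$ and $A_n=A(a^n)$, and let $A_n'$ be the union of the corresponding blocks of $X'$. We choose tame pieces $C_n\ni a^n$ with almost connected stabilisers $L_n\leqslant H(a^n)$ and with $\pr(C_{n+1})\subseteq C_n$. To obtain $C_{n+1}$, apply Lemma \ref{pieces} with $O$ the preimage of $L_n$ under restriction and with $\delta$ such that $B(a^n,\delta)\subseteq C_n$. Note that restriction maps $L_{n+1}$ into $L_n$.

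Let $T_n$ be the set of isomorphisms $\varphi\colon A_n\to A_n'$ with $\varphi(a^n)\in\sigma C_n$. By (1), (2) and \eqref{tame}, $\tau(C_n)=\tau(\sigma C_n)$, so $T_n\neq\emptyset$ by Lemma \ref{types}. Each $\varphi\in T_n$ maps $C_n$ onto $\sigma C_n$. Hence $L_n$ acts simply transitively on $T_n$ by $h\cdot\varphi=\varphi h\inv$.

If $\varphi\in T_{n+1}$, then $\varphi(a^n)\in\ov{\sigma C_n}$ by (4), and $\tau(\varphi(a^n))=\tau(a^n)$. Thus $\varphi(a^n)\in\sigma C_n$, and $\varphi$ restricts to an element of $T_n$. Lemma \ref{ML} now gives a coherent sequence $\varphi_n\in T_n$, whose union is an isomorphism $X\to X'$.
\end{proof}

\subsection{The reduction}
Let $G$ be a locally compact Polish group.

\begin{defn}
A \emph{gauge} on $G$ is a continuous length function $\ell\colon G\to[0,1]$ such that
\begin{enumerate}
\item[(G1)] the set $\{\ell<1\}$ is relatively compact,
\item[(G2)] $\ell(g^2)\geqslant\frac32\ell(g)$ whenever $\ell(g)<\frac12$,
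\item[(G3)] $\inf_{h\in G}\max\{\ell(h),\ell(h\inv g)\}\leqslant\frac12$ whenever $\ell(g)<1$.
\end{enumerate}
We let $\Gamma(G)$ be the set of gauges, with the uniform metric.
\end{defn}

Condition (G2) is a form of the escape property of Gleason metrics \cite{Tao}. For an identity neighbourhood $V$ and a compact set $E$, let $\Gamma(V,E)$ be the set of gauges that are at most $\frac13$ on $V$ and equal to $1$ off $E$.

\begin{lem}\label{gauges}
Every identity neighbourhood contains $\{\ell<1\}$ for some gauge $\ell$. Moreover, the sets $\Gamma(V,E)$ and the closed balls of radius $\frac16$ in $\Gamma(G)$ are compact.
\end{lem}

\begin{proof}
Let $W$ be an open identity neighbourhood. Choose an open subgroup $O$ and a compact normal subgroup $N$ of $O$, contained in $W$, such that $O/N$ is a Lie group. Fix a left-invariant Riemannian metric on $O/N$ and let $\rho(x)\in[0,\infty]$ be the distance from $1$ to $x$. As $\rho(\exp v)/|v|\to1$ for $v\to0$, we have $\rho(x^2)\geqslant\frac32\rho(x)$ near $1$. Define $\ell(g)=\min\{1,\lambda\rho(gN)\}$ on $O$ and $\ell=1$ off $O$. For large $\lambda$, this length function satisfies (G1), (G2) and $\{\ell<1\}\subseteq W$. Midpoints of geodesics give (G3).

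If $\ell\in\Gamma(V,E)$ and $g,g^2,g^4,\dots,g^{2^{k-1}}\in V$, then $\ell(g)\leqslant(2/3)^k$ by (G2). Since $|\ell(xg)-\ell(x)|\leqslant\ell(g)$, the family $\Gamma(V,E)$ is equicontinuous. It is also closed under uniform limits, and so is compact by the Arzel\`a--Ascoli theorem.

Finally, suppose $\|\ell'-\ell\|\leqslant\frac16$. Then $\ell'\leqslant\frac13$ on $V=\{\ell<\frac16\}$. If $\ell'(g)<1$, then by (G3) $g$ is a product of two elements of $\{\ell'<\frac23\}\subseteq\{\ell<1\}$. So the closed ball around $\ell$ is contained in $\Gamma(V,E)$, where $E$ is the closure of $\{\ell<1\}\cdot\{\ell<1\}$.
\end{proof}

The group $G$ acts on functions by $(gf)(x)=f(g\inv x)$, and $\|g\ell-\ell\|=\ell(g)$ for every gauge $\ell$. Put
$$
X(G)=\{g\ell\mid g\in G,\ \ell\in\Gamma(G)\}.
$$
In the uniform metric this is a continuous image of $G\times\Gamma(G)$, and hence $\sigma$-compact. Suppose $\|g'\ell'-g\ell\|\leqslant\frac1{12}$. Evaluating at $g'$ gives $\ell(g\inv g')\leqslant\frac1{12}$, so $\|g'\ell-g\ell\|\leqslant\frac1{12}$ and $\|\ell'-\ell\|\leqslant\frac16$. By (G1) and Lemma \ref{gauges}, closed balls of radius $\frac1{12}$ in $X(G)$ are therefore compact.

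Let $d(f,f')\in[0,\infty]$ be the infimum of $\sum_i\|f_i-f_{i+1}\|$ over finite chains from $f$ to $f'$ in $X(G)$ with steps $<\frac1{24}$. The metric $d$ is $G$-invariant, dominates the uniform metric, and agrees with it at distances $<\frac1{24}$. By merging steps, a chain of length at most $R$ can be replaced by one with at most $48R+1$ steps. Also, the $\frac1{24}$-neighbourhood of a relatively compact set is relatively compact. So closed $d$-balls of finite radius are compact. Adding the predicates
$$
P_n(f_1,\dots,f_n,f_1',\dots,f_n')=\inf_{g\in G}\max_{i\leqslant n}\|gf_i-f_i'\|,
$$
we obtain a piecewise proper structure $\mathcal X(G)$.

\begin{prop}\label{lcinv}
Locally compact Polish groups $G$ and $H$ are isomorphic if and only if $\mathcal X(G)\cong\mathcal X(H)$.
\end{prop}

\begin{proof}
The construction refers only to the topological group, which gives one direction. For the other, the action of $G$ on $X(G)$ is continuous. The identity $\|g\ell-\ell\|=\ell(g)$ and Lemma \ref{gauges} show that $G\to\Iso(X(G),d)$ is a topological embedding. Its image is a Polish subgroup, hence closed. It therefore consists exactly of the isometries $u$ with $P_n(f_1,\dots,f_n,uf_1,\dots,uf_n)=0$ for all $n$ and all $f_i$. So an isomorphism $\mathcal X(G)\to\mathcal X(H)$ conjugates the image of $G$ onto that of $H$.
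\end{proof}

\subsection{Definability of the reduction}
It remains to compute a code for $\mathcal X(G)$ from $G\in\mathbf{LCG}$. Say that $c\in[0,1]^\N$ is a \emph{code over $G$} if $s_n(G)\mapsto c_n$ is a well-defined $d_{\mathbb G}$-uniformly continuous function. This is a Borel condition on $(G,c)$. The function then extends continuously to a function $\ell_c$ on $G$, and $\ell_c(g)$ is Borel in $(G,c,g)$. Every gauge has a code.

Let $j$ be least such that the open ball of radius $2/j$ around $1$ in $G$ is totally bounded. Then $j$ is a Borel function of $G$. As $d_{\mathbb G}$ is complete on the locally compact group $G$, closed balls of radius $1/j$ are compact. Let $V_k$ be the open ball of radius $1/k$ around $1$, and let $E_k$ be the union of the closed balls of radius $1/j$ around the $s_i(G)$, $i\leqslant k$. Then $\Gamma(G)=\bigcup_k\Gamma(V_k,E_k)$.

By continuity, the conditions for $\ell_c\in\Gamma(V_k,E_k)$ need only be tested on the $s_n(G)$, and the infimum in (G3) may be taken over these points. So the set of such pairs $(G,c)$ is Borel. By Lemma \ref{gauges}, its section at $G$ is compact and is homeomorphic to $\Gamma(V_k,E_k)$ via $c\mapsto\ell_c$. The sections of a Borel set with compact sections depend in a Borel way on the parameter \cite[28.8]{Kechris}. Applying the Kuratowski--Ryll-Nardzewski selectors and letting $k$ vary, we obtain in a Borel way codes for a dense sequence $(\ell_m)$ in $\Gamma(G)$.

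The functions $s_n(G)\ell_m$ are dense in $X(G)$. On them, the uniform metric, the metric $d$ and the predicates $P_n$ are given by countable suprema and infima of Borel functions of $G$. Together with Propositions \ref{pp} and \ref{lcinv}, this proves Theorem \ref{lc}.

\section{Roelcke precompact groups}\label{sec:rpc}

\begin{thm}\label{rpc}
Topological isomorphism on $\mathbf{RPC}$ is Borel bireducible with $\Egrp$. Moreover, there is a Borel reduction of $\Egrp$ to it whose values are topologically simple groups.
\end{thm}

The upper bound is the theorem of \cite{RZ}, so here our concern is the lower bound.

\subsection{Urysohn spaces over a base}
Throughout, $X$ and $Y$ are non-empty complete separable metric spaces of diameter at most $\frac13$. An \emph{$X$-space} is a metric space $A$ of diameter at most $1$ with a $1$-Lipschitz map $\pi\colon A\to X$. Embeddings of $X$-spaces are isometric and commute with $\pi$. A one-point extension of $A$ is described by a pair $(x,f)$, where $x\in X$ and, for all $a,a'\in A$,
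\begin{equation}\label{kat}
|f(a)-f(a')|\leqslant d(a,a')\leqslant f(a)+f(a'),\qquad d(x,\pi a)\leqslant f(a)\leqslant1.
\end{equation}
A point $b$ \emph{realises} $(x,f)$ if $\pi b=x$ and $d(b,a)=f(a)$ for all $a\in A$. A complete separable $X$-space is \emph{Urysohn over $X$} if it realises all such pairs over all of its finite subsets.

The following is the bounded version of a result of Doucha \cite{Doucha}. We prove it by M. Kat\v etov's method \cite{Katetov}.

\begin{lem}
Up to isomorphism, there is exactly one Urysohn space $M(X)$ over $X$. Every isomorphism between finite subsets of $M(X)$ extends to an automorphism.
\end{lem}

\begin{proof}
Uniqueness and homogeneity follow by back-and-forth along dense sequences.

For existence, note that a pair $(x,f)$ over a finite subset $F$ of an $X$-space $A$ extends to a pair over $A$ by the formula $f(a)=\min\{1,\min_{c\in F}(f(c)+d(c,a))\}$. Let $E(A)$ be the set of pairs so obtained, with the metric $\max\{d(x,x'),\|f-f'\|\}$ and the map $(x,f)\mapsto x$. If $A$ is separable, $E(A)$ is a separable $X$-space. It contains $A$ via $a\mapsto(\pi a,d(a,\cdot))$, and the point $(x,f)$ realises the pair $(x,f)$. Iterating from $A=X$ and taking the union, we get a separable $X$-space $M_0$ realising all pairs over its finite subsets. Let $M$ be its completion.

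Let $(x,f)$ be a pair over a non-empty finite $F\subseteq M$. Extend $f$ to $M$ and approximate $F$ by points of $M_0$. This gives points $b$ with $\pi b=x$ whose error $e(b)=\max_{a\in F}|d(b,a)-f(a)|$ is arbitrarily small. Given such a point $b_n$ with $e(b_n)\leqslant2^{-n}$, setting $f(b_n)=e(b_n)$ preserves \eqref{kat}. So we can find $b_{n+1}$ over $x$ with $e(b_{n+1})\leqslant2^{-n-1}$ and $d(b_n,b_{n+1})\leqslant2^{-n+1}$. The limit of the $b_n$ realises $(x,f)$.
\end{proof}

Let $G=G(X)$ be the automorphism group of $M(X)$, a closed subgroup of its isometry group. The orbits of $G$ are the fibres $\pi\inv(x)$. Each fibre is a Urysohn sphere, and the distance between the fibres over $x$ and $y$ is $d(x,y)$.

Finite sets $A,B\supseteq C$ are \emph{free over $C$} if
$$
d(a,b)=\min\big\{1,\min_{c\in C}(d(a,c)+d(c,b))\big\}\qquad(a\in A,\ b\in B).
$$
This formula amalgamates any two finite $X$-spaces over a common subspace. Hence, for all finite $A,B\supseteq C$ in $M(X)$, there is $g\in G_C$ with $gA$ and $B$ free over $C$. In particular,
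\begin{equation}\label{disp}
\max_{g\in G_a}d(gb,b)=\min\{1,2d(a,b)\},
\end{equation}
so $a$ is the only point fixed by $G_a$.

When $X$ is a point, $G$ is the isometry group of the Urysohn sphere. In that case, Lemmas \ref{isrpc} and \ref{simple} below are due to V. Uspenskij \cite{Uspenskij}.

\begin{lem}\label{isrpc}
$G(X)$ is Roelcke precompact.
\end{lem}

\begin{proof}
Let $a=(a_1,\dots,a_n)$ and $V=\{g\mid d(ga_i,a_i)\leqslant\epsilon\text{ for all }i\}$. By compactness of $[0,1]^{n\times n}$, it suffices to show that $h\in VgV$ whenever the matrices $[d(a_i,ga_j)]$ and $[d(a_i,ha_j)]$ differ by at most $\epsilon$ in each entry.

Consider the $2n$-tuples $u=(a,ga)$ and $v=(a,ha)$. Setting
$$
d(u_i,v_j)=\min\big\{1,\min_k(d(u_i,u_k)+\epsilon+d(v_k,v_j))\big\}
$$
makes their disjoint union an $X$-space. Embedding it in $M(X)$ over $u$ and using homogeneity, we find $w\in G$ with $d(wv_i,u_i)\leqslant\epsilon$ for all $i$. Then $w\in V$ and $g\inv wh\in V$, so $h\in VgV$.
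\end{proof}

The next lemma is a quantitative relative of K. Slutsky's theorem on the group generated by two stabilisers in the Urysohn space \cite{Slutsky}.

\begin{lem}\label{gen}
For each $\delta>0$ there is $N$ with the following property. If $F,F'\subseteq M(X)$ are non-empty finite sets with $d(F,F')\geqslant\delta$, then every element of $G$ is a product of at most $N$ elements of $G_F\cup G_{F'}$.
\end{lem}

\begin{proof}
Let $F_k=F'$ for even $k$ and $F_k=F$ for odd $k$. We construct products $w_k$ of $k$ elements of $G_F\cup G_{F'}$ with
$$
d(F,w_kF_k)\geqslant\min\{1,(k+1)\delta\}.
$$
Take $w_0=1$. Given $w_k$, put $C=w_kF_k$ and choose $v\in G_C$ so that $C\cup vw_kF_{k+1}$ and $C\cup F$ are free over $C$. Then $w_{k+1}=vw_k$ lies in $w_kG_{F_k}$, and the required inequality follows from freeness. For an odd $k\geqslant1/\delta$, the element $w=w_k$ thus satisfies $d(F,wF)=1$.

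By homogeneity, every $w'$ with $d(F,w'F)=1$ belongs to $G_FwG_F$. Given $g\in G$, choose $w'$ with $d(F\cup gF,w'F)=1$. Then $w'$ and $g\inv w'$ both lie in $G_FwG_F$. So $N=2(k+2)$ works.
\end{proof}

\begin{lem}\label{vanish}
Let $\ell$ be a continuous length function on $G(X)$ and let $\delta>0$. Suppose that for every non-empty finite $F\subseteq M(X)$ there is $k\in G$ with $\ell(k)=0$ and $d(F,kF)\geqslant\delta$. Then $\ell=0$.
\end{lem}

\begin{proof}
Given $\eta>0$, choose $F$ with $\ell\leqslant\eta$ on $G_F$, and take $k$ as in the hypothesis. Then also $\ell\leqslant\eta$ on $G_{kF}=kG_Fk\inv$. By Lemma \ref{gen}, $\ell\leqslant N\eta$ on $G$, where $N$ does not depend on $\eta$.
\end{proof}

\begin{lem}\label{simple}
$G(X)$ is topologically simple.
\end{lem}

\begin{proof}
Let $H$ be a closed normal subgroup containing an element $g$ with $ga\neq a$, and put $s=\min\{\frac12,d(a,ga)\}$. Let $F$ be finite. Placing a copy of $F$ at constant distance $1-s$ from $a$ and $1$ from $ga$ defines an $X$-space. So there is $u\in G$ such that $uF$ is in this position. All points of $guF$ are at distance $1-s$ from $ga$, whence $d(uF,guF)\geqslant s$. Thus $k=u\inv gu\in H$ satisfies $d(F,kF)\geqslant s$.

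The distance to $H$ in a compatible left-invariant metric is a continuous length function vanishing exactly on $H$. By Lemma \ref{vanish}, $H=G$.
\end{proof}

\subsection{Recovering the base}

\begin{prop}\label{recon}
For every topological isomorphism $\Phi\colon G(X)\to G(Y)$, there is a unique surjective isometry $\theta\colon M(X)\to M(Y)$ with $\Phi(g)=\theta g\theta\inv$ for all $g$. It maps fibres onto fibres and so induces an isometry of $X$ onto $Y$.
\end{prop}

\begin{proof}
Let $G=G(X)$ act on $M(Y)$ by $g\cdot b=\Phi(g)b$. Fix $a\in M(X)$ and define
$$
\ell(g)=d(ga,a)\quad(g\in G),\qquad r(b)=\sup_{h\in G_a}d(h\cdot b,b)\quad(b\in M(Y)).
$$
The function $r$ is $2$-Lipschitz. We first show that it has exactly one zero.

\emph{Step 1: $\inf r=0$.} Suppose that $r>c>0$ everywhere, and let $F\subseteq M(Y)$ be finite and non-empty. For $b\in F$, pick $h_b\in G_a$ with $d(h_b\cdot b,b)>c$. By continuity, there is a finite $A\subseteq M(X)$ containing $a$ such that $G_A$ moves each point of $F$ by less than $c/4$. Choose $k\in G_a$ so that $kA$ and $A\cup\bigcup_{b\in F}h_bA$ are free over $\{a\}$.

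Let $b,b'\in F$. By freeness, the map equal to $h_b$ on $A$ and to the identity on $kA$ is a partial isomorphism, so it extends to some $g\in G$. Since $h_b\inv g$ and $k\inv gk$ lie in $G_A$,
\begin{align*}
c&<d(h_b\cdot b,g\cdot b)+d(g\cdot b,gk\cdot b')+d(gk\cdot b',k\cdot b')+d(k\cdot b',b)\\
&<c/2+2d(b,k\cdot b').
\end{align*}
Hence $d(F,\Phi(k)F)\geqslant c/4$, while $\ell(k)=0$. Lemma \ref{vanish}, applied to $\ell\circ\Phi\inv$ on $G(Y)$, gives $\ell=0$. This is absurd.

\emph{Step 2: for all $b,b'\in M(Y)$,}
\begin{equation}\label{cauchy}
\min\{1,2d(b,b')\}\leqslant3\max\{r(b),r(b')\}.
\end{equation}
By \eqref{disp}, there are $g,g'\in G$ with $g\cdot b=b$, $g'\cdot b'=b'$ and
$$
d(g\cdot b',b')=d(g'\cdot b,b)=\min\{1,2d(b,b')\}.
$$
By symmetry, we may assume that $\ell(g)\leqslant t:=\ell(g')$. There is then a point $p$ in the fibre of $a$ with $d(a,p)=d(p,ga)=t$. By homogeneity, $p=hg'a$ for some $h\in G_a$. As $(hg')\inv ga$ is also at distance $t$ from $a$, it equals $h'g'a$ for some $h'\in G_a$. Thus $g\in G_ag'G_ag'G_a$. Since $g'$ fixes $b'$, it follows that $d(g\cdot b',b')\leqslant3r(b')$.

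\emph{Step 3: the map $\theta$.} By Steps 1 and 2, any sequence along which $r$ tends to $0$ is Cauchy, and such sequences exist. So $r$ has a zero, which is unique by \eqref{cauchy}. In other words, $\Phi(G_a)$ has a unique fixed point $\theta(a)$. Uniqueness gives $\theta(ga)=\Phi(g)\theta(a)$, and shows that no other map can implement $\Phi$.

Let $\theta'$ be obtained in the same way from $\Phi\inv$. Then $G_a$ fixes $\theta'\theta(a)$, so $\theta'\theta(a)=a$ by \eqref{disp}. Similarly $\theta\theta'$ is the identity. Hence $\theta$ is an equivariant bijection, and it maps orbits, that is, fibres, onto fibres.

\emph{Step 4: $\theta$ is an isometry.} Fix a fibre of $M(X)$. Two pairs in it are in the same $G$-orbit exactly when they have the same distance. So there is a bijection $\phi$ of $[0,1]$ with $d(\theta a,\theta a')=\phi(d(a,a'))$ on this fibre. Both $\phi$ and $\phi\inv$ preserve the triples that satisfy the triangle inequalities, since these are the side lengths of triangles in a fibre.

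Considering the triples $(t/2,t/2,u)$, we see that $\phi$ maps each $[0,t]$ onto an initial segment. So $\phi$ is increasing. Considering the largest possible third side, we then get $\phi(s+t)=\phi(s)+\phi(t)$ whenever $s+t<1$. Therefore $\phi$ is the identity, and $\theta$ is isometric on each fibre.

By \eqref{disp}, $\theta$ now preserves $\min\{1,2d(a,a')\}$ for arbitrary $a,a'$, and thus all distances less than $\frac12$. Suppose $d(a,a')\geqslant\frac12$. Since $X$ has diameter at most $\frac13$, there is a point $p$ in the fibre of $a'$ with $d(a,p)=\frac13$ and $d(p,a')=d(a,a')-\frac13$. Both of these distances are preserved, so $d(\theta a,\theta a')\leqslant d(a,a')$. The same argument applies to $\theta\inv$.
\end{proof}

Conversely, if $u\colon X\to Y$ is a surjective isometry, then $(M(X),u\circ\pi)$ is Urysohn over $Y$. Hence $u$ is induced by an isometry $M(X)\to M(Y)$, which conjugates $G(X)$ onto $G(Y)$. Writing $\Out(G)$ for the group of topological automorphisms modulo the inner ones, we have proved the following.

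\begin{cor}\label{base}
The topological groups $G(X)$ and $G(Y)$ are isomorphic if and only if $X$ and $Y$ are isometric. Moreover, $\Out(G(X))\cong\Iso(X)$ as groups.
\end{cor}

Every Polish group is the isometry group of a complete separable metric space \cite{GK}, and we may replace its metric $d$ by $d/(3+3d)$. So every Polish group is isomorphic, as a group, to $\Out(G)$ for a topologically simple Roelcke precompact Polish group $G$.

\subsection{The reduction}
For a non-empty compact $K\subseteq\mathcal Q$, let $X_K=C(K,[0,\frac13])$ with the uniform metric. This is a closed ball of the real Banach space $C(K)$. By P. Mankiewicz's theorem \cite{Mankiewicz}, a surjective isometry between convex sets with non-empty interior in normed spaces extends to an affine isometry of the spaces. So, by the Banach--Stone theorem, $X_K$ and $X_L$ are isometric if and only if $K$ and $L$ are homeomorphic.

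Fix a Urysohn space $(M,\pi)$ over $X_{\mathcal Q}$, and let $\pi_K(a)$ be the restriction of the function $\pi(a)$ to $K$.

\begin{lem}
$(M,\pi_K)$ is Urysohn over $X_K$.
\end{lem}

\begin{proof}
Let $(x,f)$ satisfy \eqref{kat} for $\pi_K$ over a finite set $A$. Define continuous functions on $\mathcal Q$ by
$$
p=\max\big\{0,\max_{a\in A}(\pi(a)-f(a))\big\},\qquad q=\min\big\{\tfrac13,\min_{a\in A}(\pi(a)+f(a))\big\}.
$$
Since $\|\pi(a)-\pi(a')\|\leqslant f(a)+f(a')$, we have $p\leqslant q$. Also $p\leqslant x\leqslant q$ on $K$. By Tietze's theorem and truncation, $x$ has a continuous extension $\tilde x$ with $p\leqslant\tilde x\leqslant q$. Then $(\tilde x,f)$ satisfies \eqref{kat} for $\pi$, and any point realising it realises $(x,f)$.
\end{proof}

It follows that
$$
G^K=\{g\in\Iso(M)\mid\pi_K\circ g=\pi_K\}
$$
is isomorphic to $G(X_K)$. It is therefore Roelcke precompact and topologically simple. By Corollary \ref{base}, $G^K\cong G^L$ if and only if $K$ and $L$ are homeomorphic.

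\subsection{Definability of the reduction}
The sets $O=\{g\mid d(ga_i,b_i)<\epsilon\text{ for }i\leqslant n\}$ form a basis for $\Iso(M)$. By the extension property and homogeneity of $(M,\pi_K)$, the group $G^K$ meets $O$ if and only if there is a matrix $t\in[0,1]^{n\times n}$ such that
\begin{enumerate}
\item taking $t_{ij}$ as the distance from $a_i$ to $b_j$ extends the metrics on the two tuples to a pseudometric on their disjoint union,
\item $t_{ij}\geqslant\|\pi_K(a_i)-\pi_K(b_j)\|$ for all $i,j$,
\item $t_{ii}<\epsilon$ for all $i$.
\end{enumerate}
The first two conditions are closed in $(K,t)$ and the third is open. So $\{K\mid G^K\cap O\neq\emptyset\}$ is the projection of a $\sigma$-compact set, and $K\mapsto G^K$ is Borel. As homeomorphism of compacta is bireducible with $\Egrp$, Theorem \ref{rpc} follows.

\section{Oligomorphic groups}\label{sec:olig}

\begin{thm}\label{olig}
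Topological isomorphism on $\mathbf{OLG}$ is Borel bireducible with $\Einf$.
\end{thm}

The upper bound is the main theorem of \cite{NST}. For the lower bound, we again build a generic structure over a base, which is now a connected locally finite graph $T$ with vertex set $\N$. To make the group oligomorphic, a single fibre must determine all the others. We achieve this with a coloured version of E. Hrushovski's $\omega$-categorical pseudoplane; see \cite{EGT} for an account of the original construction.

\subsection{Pseudoplanes over a graph}
A \emph{$T$-graph} is a graph $A$ with a graph homomorphism $\pi\colon A\to T$, and $\pi(a)$ is the \emph{colour} of $a$. Embeddings preserve colours, and subsets are viewed as induced subgraphs. For finite $A$ with $e(A)$ edges, put $\delta(A)=2|A|-e(A)$. Then
$$
\delta(A\cup B)+\delta(A\cap B)\leqslant\delta(A)+\delta(B).
$$
Equality holds when every edge of $A\cup B$ lies in $A$ or in $B$. In that case $A\cup B$ is the \emph{free amalgam} of $A$ and $B$ over $A\cap B$.

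Call a $T$-graph \emph{admissible} if each of its finite subsets $B$ satisfies
\begin{equation}\label{adm}
|B|\leqslant1+2^{\delta(B)-3}.
\end{equation}
Thus sets with at least $1,2,3,4$ elements have $\delta$ at least $2,3,4,5$ respectively. In particular, there are no cycles of length $3$ or $4$.

A finite subset $A$ of an admissible graph $B$ is \emph{closed} in $B$ if $\delta(A')>\delta(A)$ for all finite $A'$ with $A\subsetneq A'\subseteq B$. The empty set and singletons are always closed. The inequality for $\delta$ shows that, if $A$ is closed in $B$, then $A\cap Y$ is closed in $Y$ for every $Y\subseteq B$. It follows that being closed is transitive.

Let $S\subseteq B$ be finite. Among the finite supersets of $S$ with least $\delta$, there is by \eqref{adm} one of largest size, say $Y$. It is closed. If $A\supseteq S$ is closed, then $A\cap Y$ is closed in $Y$, so $Y\subseteq A$ by minimality of $\delta(Y)$. Hence $Y$ is the least closed superset of $S$, which we denote by $\cl(S)$. In particular, intersections of closed sets are closed, and
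\begin{equation}\label{clbound}
\delta(\cl(S))\leqslant\delta(S),\qquad|\cl(S)|\leqslant1+2^{2|S|-3}.
\end{equation}
Every connected component of $\cl(S)$ meets $S$, since otherwise deleting it would lower $\delta$.

\begin{lem}
If $A$ is closed in the finite admissible graphs $B_1$ and $B_2$, then their free amalgam $E$ over $A$ is admissible, and $B_1$ and $B_2$ are closed in $E$.
\end{lem}

\begin{proof}
If $B_1\subsetneq Y\subseteq E$, then $\delta(Y)-\delta(B_1)=\delta(Y\cap B_2)-\delta(A)>0$, and symmetrically for $B_2$. Each subset of $E$ is a free amalgam of the same kind, so it suffices to check \eqref{adm} for $E$ itself. We may assume $|B_1|\geqslant|B_2|>|A|$.

If $A\neq\emptyset$, then $\delta(E)\geqslant\delta(B_1)+1$ and
$$
|E|-1\leqslant2(|B_1|-1)\leqslant2^{\delta(B_1)-2}\leqslant2^{\delta(E)-3}.
$$
If $A=\emptyset$, then $\delta(E)\geqslant\delta(B_1)+2\geqslant4$ and
\[
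|E|-1\leqslant1+2^{\delta(B_1)-2}\leqslant2^{\delta(B_1)-1}\leqslant2^{\delta(E)-3}.\qedhere
\]
\end{proof}

By repeated free amalgamation, we build a chain of finite admissible graphs, each closed in the next, whose union $M(T)$ has the following extension property. Whenever $A$ is closed both in $M(T)$ and in a finite admissible graph $B$, there is an embedding of $B$ into $M(T)$ over $A$ with closed image. By back-and-forth, $M(T)$ is the unique countable admissible $T$-graph with this property, and every isomorphism between closed subsets extends to an automorphism. Let $G=G(T)$ be the group of colour-preserving automorphisms. Its orbits on vertices are the fibres $\pi\inv(t)$.

Say that closed sets $A,B\subseteq M(T)$ are \emph{independent over $C$} if $A\cap B=C$ and $A\cup B$ is closed and is their free amalgam. For all closed $A,B$ and closed $C\subseteq A\cap B$, the extension property gives $g\in G_C$ with $gA$ and $B$ independent over $C$. Since $B$ may be taken arbitrarily large, all $G_C$-orbits outside $C$ are infinite.

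\begin{lem}\label{isolig}
Restriction to the fibre $\pi\inv(0)$ is a topological isomorphism of $G(T)$ onto an oligomorphic group.
\end{lem}

\begin{proof}
Let $a$ be an $n$-tuple from the fibre. The size of $\cl(a)$ is bounded in terms of $n$, and each of its components meets $a$. So its colours lie in a fixed ball around $0$ in $T$, which is finite. There are thus finitely many isomorphism types of pairs $(\cl(a),a)$, and hence finitely many orbits of such tuples.

Let $b$ have colour $t$ and let $t'$ be adjacent to $t$. A path with three vertices is admissible, so $b$ has two distinct neighbours $a,a'$ of colour $t'$. As there are no $4$-cycles, $G_{\{a,a'\}}\leqslant G_b$. By induction on the distance from $t$ to $0$, every $G_b$ contains the pointwise stabiliser of a finite subset of $\pi\inv(0)$. So restriction is a topological embedding, and its image is closed because $G$ is Polish.
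\end{proof}

\subsection{Recovering the graph}
The following lemma expresses weak elimination of imaginaries, a familiar feature of free amalgamation constructions.

\begin{lem}\label{wei}
If $A,B\subseteq M(T)$ are closed and $C=A\cap B$, then $G_A$ and $G_B$ generate $G_C$.
\end{lem}

\begin{proof}
Let $H\leqslant G_C$ be the subgroup they generate. We first find $w\in H$ with $A$ and $wA$ independent over $C$.

Put $D=\cl(A\cup B)$, and let $F_i=A$ for even $i$ and $F_i=B$ for odd $i$. We define $w_i\in H$, starting with $w_1=1$, and write
$$
A_0=A,\qquad A_i=w_iF_i,\qquad D_i=w_iD,\qquad E_i=D_1\cup\dots\cup D_i.
$$
Given that $E_i$ is closed, choose $v\in G_{A_i}$ with $vD_i$ and $E_i$ independent over $A_i$, and set $w_{i+1}=vw_i\in w_iG_{F_i}$. Then $E_{i+1}$ is closed, $A_i\cup A_{i+1}\subseteq D_{i+1}$ and $A_i\cap A_{i+1}=C$.

Fix an even $n$. For $0<i<n$, let $R_i=D_{i+1}\cup\dots\cup D_n$. Every edge of $E_n$ lies in some $D_j$, and $D_{j+1}\cap E_j=A_j\subseteq D_j$ for each $j$. So $E_n$ is the free amalgam of $E_i$ and $R_i$ over $A_i$. For $i+2\leqslant j\leqslant n$, it follows that $A_i\cap A_j\subseteq E_{i+1}\cap R_{i+1}=A_{i+1}$. Hence the sets $A_i\setminus C$ are pairwise disjoint.

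The size of $Y=\cl(A_0\cup A_n)\subseteq E_n$ is bounded independently of $n$ by \eqref{clbound}. So, for large $n$, there is $0<i<n$ with $Y\cap A_i=C$. Then $Y$ is the free amalgam over $C$ of $Y\cap E_i\supseteq A_0$ and $Y\cap R_i\supseteq A_n$. As $A_0$ and $A_n$ are closed,
\begin{align*}
\delta(Y)&=\delta(Y\cap E_i)+\delta(Y\cap R_i)-\delta(C)\\
&\geqslant\delta(A_0)+\delta(A_n)-\delta(C)=\delta(A_0\cup A_n)\geqslant\delta(Y).
\end{align*}
Equality forces $Y=A_0\cup A_n$. Thus $w=w_n$ is as required.

By homogeneity, every $w'\in G_C$ with $A$ and $w'A$ independent over $C$ lies in $G_AwG_A\subseteq H$. Given $g\in G_C$, choose $w'\in G_C$ with $w'A$ and $\cl(A\cup gA)$ independent over $C$. The sets $A\cup w'A$ and $gA\cup w'A$ are closed in this free amalgam, so $w'A$ is independent from both $A$ and $gA$ over $C$. Hence $w'$ and $g\inv w'$ belong to $H$, and so does $g$.
\end{proof}

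\begin{prop}\label{graph}
The topological groups $G(T)$ and $G(T')$ are isomorphic if and only if the graphs $T$ and $T'$ are isomorphic.
\end{prop}

\begin{proof}
One direction follows from the uniqueness of $M(T)$. For the other, we recover the closed sets from the open subgroups, in the usual way (compare \cite{NP}).

By Lemma \ref{wei}, for each open $H\leqslant G(T)$ there is a least closed set $C$ with $G_C\leqslant H$. Call it $\supp(H)$. Since $\supp(gHg\inv)=g\supp(H)$, the group $H$ preserves $\supp(H)$, and so $G_{\supp(H)}$ has finite index in $H$. Because $G_C$-orbits outside a closed set $C$ are infinite, we have $\supp(G_C)=C$, and
$$
\supp(H')\subseteq\supp(H)\iff[H:H\cap H']<\infty.
$$
A topological isomorphism $\Phi\colon G(T)\to G(T')$ therefore induces an inclusion-preserving bijection $\supp(H)\mapsto\supp(\Phi(H))$ between the closed sets of $M(T)$ and of $M(T')$, whose inverse also preserves inclusion. The minimal non-empty closed sets are the singletons. So this map comes from a bijection $\theta\colon M(T)\to M(T')$ that commutes with $\cl$ and satisfies $\theta(ga)=\Phi(g)\theta(a)$.

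We claim that distinct vertices $a$ and $c$ are adjacent if and only if $c\in\cl\{a,b\}$ for some $b\notin\{a,c\}$. If they are adjacent, let $b$ be another neighbour of $c$. Then $\{a,b\}$ is not closed in $\{a,b,c\}$, so $c\in\cl\{a,b\}$. Conversely, suppose $c\in\cl\{a,b\}$. By \eqref{clbound}, $\cl\{a,b\}=\{a,b,c\}$ and $\delta\{a,b,c\}\leqslant\delta\{a,b\}$. So $c$ is adjacent to both $a$ and $b$.

Thus $\theta$ is a graph isomorphism, and it maps fibres onto fibres because these are the orbits. Two vertices of $T$ are adjacent exactly when some edge joins their fibres, so $\theta$ induces an isomorphism $T\to T'$.
\end{proof}

\subsection{Definability of the reduction}
We construct $M(T)$ on the set $\N$ using a fixed list, with infinite repetitions, of all pairs $(A,B)$, where $A\subseteq\N$ is finite and $B$ is a finite $\N$-coloured graph containing $A$. At each stage we check whether $B$ is an admissible $T$-graph and $A$ is a common closed subgraph of $B$ and the current graph. If so, we amalgamate freely, using the least unused integers. Each stage depends on finitely much of $T$, so $T\mapsto M(T)$ is Borel.

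Enumerating $\pi\inv(0)$ in increasing order turns $G(T)$ into an element of $\mathbf{OLG}$, by Lemma \ref{isolig}. This group contains an element sending a tuple $a$ to a tuple $b$ if and only if some isomorphism $\cl(a)\to\cl(b)$ does so. That is a Borel condition on $T$. By Proposition \ref{graph}, we have therefore Borel reduced isomorphism of connected locally finite graphs to isomorphism on $\mathbf{OLG}$. This proves Theorem \ref{olig}.

\section{An application to model theory}
Fix a countable relational language with infinitely many symbols of each arity. The $\omega$-categorical structures with universe $\N$ in this language form a Borel set, and \cite{RZ} shows that bi-interpretability on this set is classifiable by countable structures. We can now identify its complexity exactly.

\begin{thm}\label{biint}
Bi-interpretability of $\omega$-categorical structures is Borel bireducible with $\Einf$.
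\end{thm}

\begin{proof}
Two $\omega$-categorical structures are bi-interpretable if and only if their automorphism groups are topologically isomorphic \cite{AZ}. The map taking such a structure to its automorphism group in $\mathbf{OLG}$ is Borel \cite{RZ}. In the other direction, naming the orbits on tuples gives a Borel map taking each $G\in\mathbf{OLG}$ to an $\omega$-categorical structure with automorphism group $G$ \cite[Section 2]{KNT}. So bi-interpretability is Borel bireducible with isomorphism on $\mathbf{OLG}$, and Theorem \ref{olig} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} G. Ahlbrandt and M. Ziegler, \emph{Quasi finitely axiomatizable totally categorical theories}, Ann. Pure Appl. Logic 30 (1986), 63--82.

\bibitem{DDSWY} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{Topological isomorphism of procountable groups is universal analytic}, arXiv:2609.20890.

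\bibitem{Doucha} M. Doucha, \emph{Universal and ultrahomogeneous Polish metric structures}, arXiv:1305.0501.

\bibitem{EGT} D. M. Evans, Z. Ghadernezhad and K. Tent, \emph{Simplicity of the automorphism groups of some Hrushovski constructions}, Ann. Pure Appl. Logic 167 (2016), 22--48.

\bibitem{FP} R. Feller and M. Pinsker, \emph{Decidability of interpretability}, arXiv:2602.02302.

\bibitem{FLR} V. Ferenczi, A. Louveau and C. Rosendal, \emph{The complexity of classifying separable Banach spaces up to isomorphism}, J. Lond. Math. Soc. 79 (2009), 323--345.

\bibitem{Gao} S. Gao, \emph{Invariant descriptive set theory}, CRC Press, 2009.

\bibitem{GK} S. Gao and A. S. Kechris, \emph{On the classification of Polish metric spaces up to isometry}, Mem. Amer. Math. Soc. 161 (2003), no. 766.

\bibitem{JKL} S. Jackson, A. S. Kechris and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. 2 (2002), 1--80.

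\bibitem{Katetov} M. Kat\v etov, \emph{On universal metric spaces}, in: General topology and its relations to modern analysis and algebra VI, Heldermann, 1988, 323--330.

\bibitem{Kechris} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{KNT} A. S. Kechris, A. Nies and K. Tent, \emph{The complexity of topological group isomorphism}, J. Symb. Log. 83 (2018), 1190--1203.

\bibitem{Malicki} M. Malicki, \emph{Isomorphism of locally compact Polish metric structures}, J. Symb. Log. 89 (2024); arXiv:2209.05903.

\bibitem{Mankiewicz} P. Mankiewicz, \emph{On extension of isometries in normed linear spaces}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. 20 (1972), 367--371.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{NP} A. Nies and G. Paolini, \emph{Oligomorphic groups, their automorphism groups, and the complexity of their isomorphism}, arXiv:2410.02248.

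\bibitem{NST} A. Nies, P. Schlicht and K. Tent, \emph{Coarse groups, and the isomorphism problem for oligomorphic groups}, J. Math. Log. 22 (2022); arXiv:1903.08436.

\bibitem{RZ} C. Rosendal and J. Zielinski, \emph{Compact metrizable structures and classification problems}, J. Symb. Log. 83 (2018), 165--186; arXiv:1610.00370.

\bibitem{Slutsky} K. Slutsky, \emph{Non-genericity phenomena in ordered Fra\"\i ss\'e classes}, J. Symb. Log. 77 (2012), 987--1010.

\bibitem{Tao} T. Tao, \emph{Hilbert's fifth problem and related topics}, Amer. Math. Soc., 2014.

\bibitem{Uspenskij} V. V. Uspenskij, \emph{On subgroups of minimal topological groups}, Topology Appl. 155 (2008), 1580--1606.

\bibitem{Zielinski} J. Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. 291 (2016), 635--645.

\end{thebibliography}

\end{document}
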